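\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,theorem,chngcntr}
\newcommand{\proofend}{\hfill $\blacklozenge$}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bX}{{\bf X}}
\newcommand{\spn}[1]{\langle #1\rangle}

\counterwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
{\theorembodyfont{\rmfamily}
 \newtheorem{prob}[equation]{Problem}}
{\theorembodyfont{\rmfamily}
 \newtheorem{defi}[equation]{Definition}}

\begin{document}

\title{Nearly optimal solutions to Waring's problem\\
       for finite fields of fixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{
\renewcommand{\thefootnote}{}
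\footnotetext[0]{2020 {\it Mathematics Subject Classification}: Primary
                 11P05, Secondary 11B30, 60B15, 94A17, 94B65.}
}

\section{Introduction and results}

Fix a prime $p$, and let $\F_q$ be a finite field of characteristic $p$. For a
divisor $k$ of $q-1$, the \emph{Waring number} $g(k,q)$ is the least $m$ such
that the equation
$$
  a=x_1^k+\ldots+x_m^k
$$
is solvable in $\F_q$ for every $a\in\F_q$. The nonzero $k$th powers form a
group $\Gamma$ of order $t=(q-1)/k$, and $g(k,q)$ exists precisely when
$\Gamma$ lies in no proper subfield. We assume throughout that this is so and
that $t\ge2$, and we put
$$
  L=\frac{\log q}{\log t}.
$$
There are at most $(t+1)^m$ sums of $m$ powers, so $g(k,q)\ge L/2$. The basic
question is how close $g(k,q)$ is to this counting bound.

For $k<q^{1/4}$ the Weil bound gives $g(k,q)\le2$; see the survey in
\cite{wi}. At the opposite extreme, Winterhof and van de Woestijne \cite{wiwo}
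proved that $g(k,q)=(p-1)(t-1)/2$ when $t$ is prime and $p$ is a primitive root
modulo $t$, and Kononen \cite{ko} extended their formula to prime powers $t$.
For fixed $p$ these values have order $L\log L$. Between the extremes, the
available bounds in terms of $L$ come from sum-product estimates and are
exponential. They are due to Glibichuk and Konyagin \cite{glko} for prime
fields, and to Glibichuk \cite{gl} and Cochrane and Cipra \cite{coci} in
general; the last paper gives $g(k,q)\le 633\cdot4^L$. For recent progress on
sums of two powers, see \cite{cocosp}.

In this paper we determine $g(k,q)$, for \emph{all} pairs $(k,q)$ of a given
characteristic, up to a factor that is polylogarithmic in $L$. We also find the
exact order, in the worst case, of the number of summands needed for
equidistribution.

\begin{theorem} \label{Thm1}
  For every prime $p$ there is a constant $C_p$ such that
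  $$
    L/2\le g(k,q)\le C_p\,L\,(\log 2L)^2
  $$
  for all pairs $(k,q)$ as above.
\end{theorem}

\begin{theorem} \label{Thm2}
  Let $\tau(k,q)$ be the least $m$ for which a sum of $m$ independent uniform
  elements of $\Gamma$ is within total variation distance $1/4$ of the uniform
  distribution on $\F_q$. Then
  $$
    \tau(k,q)\le C_p\,L\,(\log 2L)^2 .
  $$
  On the other hand, for every $p$ there are $c_p>0$ and pairs $(k,q)$, with
  $L$ arbitrarily large, such that $\tau(k,q)\ge c_pL(\log L)^2$ and
  $g(k,q)\ge c_pL\log L$.
\end{theorem}

{\em Remarks}. 1. No condition is imposed on the size of $t$ or on the
intersections of $\Gamma$ with subfields.

2. The upper bound in Theorem \ref{Thm1} is within one factor $\log L$ of the
best possible bound in terms of $p$ and $L$. We do not know whether this factor
can be removed.

3. The constants must depend on $p$, as the values from \cite{wiwo} with $t=3$
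show. Our results say nothing new about prime fields of growing order.

~

Both theorems come from an entropy inequality for arbitrary irreducible linear
groups (Theorem \ref{ThmMain}), which is sharp up to a constant factor. It is
stated in the next section, where we also describe its consequences for
sumsets, cyclic codes and orbital graphs.

The one deep result that we use is the polynomial Freiman--Ruzsa theorem of
Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2}; it enters in Section
\ref{SecSources}. In Section \ref{SecUpper} we bound the entropy that is lost
when independent invariant random vectors are added. Section \ref{SecGrowth}
shows that these losses cost one logarithm when the entropy is small, and only
a constant when it is close to maximal. The extremal examples are in Section
\ref{SecCon}, and the proofs are completed in Section \ref{SecProof}.

\section{An entropic reformulation} \label{SecEnt}

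Let $V$ be a nonzero finite vector space over $\F_p$, let $G\le{\rm GL}(V)$ be
irreducible, and put $v=\log|V|$. All logarithms are natural, and the constants
implied by $O$, $\ll$ and $\asymp$ depend only on $p$. For a random vector $X$
in $V$ we write $H(X)$ for its Shannon entropy, and we call
$$
  D(X)=v-H(X)
$$
its \emph{deficiency}. In Waring's problem we have $V=\F_q$ and $G=\Gamma$;
irreducibility means exactly that $\Gamma$ lies in no proper subfield.

\begin{prob} \label{prob}
  Let $Y$ be a random vector with $G$-invariant distribution. By what factor
  must the deficiency of an independent random vector $X$ decrease when $Y$ is
  added to it?
\end{prob}

\begin{theorem} \label{ThmMain}
  There is a constant $c_p>0$ with the following property. Let $Y$ have
  $G$-invariant distribution and entropy $H(Y)=v/L>0$. Then every random vector
  $X$ independent of $Y$ satisfies
  $$
    D(X+Y)\le(1-\theta)D(X),\qquad\text{where}\quad
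    \theta=\frac{c_p}{L\log 2L}.
  $$
\end{theorem}

The order of $\theta$ cannot be improved, even when $Y$ is a random $k$th
power; see Section \ref{SecCon}. For vectors of independent biased bits, an
inequality of this strength follows from ``Mrs.\ Gerber's Lemma'' of Wyner and
Ziv \cite{wyzi}. Theorem \ref{ThmMain} says that, up to a constant, no
invariant distribution does worse.

\begin{cor} \label{CorOrbit}
  Let $\Omega$ be an orbit of $G$ of size $|V|^{1/L}>1$, and let $\theta$ be as
  above. Then
  $$
    |A+\Omega|\ge|A|^{1-\theta}\,|V|^{\theta}
  $$
  for every nonempty $A\subseteq V$. Moreover, every element of $V$ is a sum of
  $O\bigl(\theta^{-1}\log(2+\theta\dim V)\bigr)$ elements of $\Omega$.
\end{cor}

The second assertion bounds the diameters of the orbital graphs of the
primitive affine group $V\rtimes G$. Bounds of a different shape, uniform in
$p$, are given in \cite{masc}. For $G=\Gamma$ these graphs are the Waring
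graphs of \cite{gaso}, and $\tau(k,q)$ is their mixing time.

There is also an interpretation in terms of codes \cite{he}. Every cyclic code
of length $t$ over $\F_p$ whose generator polynomial is irreducible of order
$t$ has the elements of $\Gamma$ as the columns of a parity check matrix. Its
covering radius, in the Hamming or the Lee metric, is therefore at most
$g(k,q)$. By Theorem \ref{Thm1}, all these codes come within a factor
$O((\log2L)^2)$ of the sphere-covering bound.

The works closest to our method are the following. Abbe, Sandon, Shashkov and
Viazovska \cite{assv} combined the polynomial Freiman--Ruzsa theorem with
invariance under a linear group in their study of Reed--Muller codes. Cohen and
Zakharov \cite{coza} found subspace structure in $\F_2^n$ under moderate
doubling, by an induction on the doubling ratio. Our Proposition
\ref{PropOverlap} uses a similar induction, and for $p=2$ a slightly weaker
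form of its first case follows from their theorem and Lemma \ref{LemSub}.

\section{Sources and subspaces} \label{SecSources}

We will condition repeatedly, so it is convenient to let random vectors carry
side information.

\begin{defi}
  A \emph{source} is a random vector $X$ in $V$ together with a random variable
  $\xi$ with finitely many values, its \emph{label}. The source is
  \emph{invariant} if the conditional law of $X$ given $\xi$, regarded as a
  random probability measure on $V$, has a $G$-invariant distribution.
\end{defi}

Entropies, deficiencies and mutual informations are always conditioned on the
labels of all sources involved. We write $(X\mid\zeta)$ for the source obtained
by adding $\zeta$ to the label. Sources that are added to each other are
independent unless we say otherwise, and their sum carries all their labels. We
write $X'$ for an independent copy of $X$, and $X^{+m}$ for a sum of $m$
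independent copies. Since $G$ acts linearly, a linear combination of
independent invariant sources is invariant, and it remains so when other linear
combinations of them are added to its label.

Put $J(Y,X)=H(X+Y)-H(X)$. Enlarging the label of $Y$ cannot increase this
quantity. Submodularity of entropy gives the well-known inequalities
\begin{equation} \label{EqJ}
  J(Y,X_1+X_2)\le J(Y,X_1),\qquad J(Y_1+Y_2,X)\le J(Y_1,X)+J(Y_2,X).
\end{equation}

The \emph{meet} of two independent sources is
$X_1\wedge X_2=(X_1\mid X_1-X_2)$. The meet of $m$ independent copies of $X$ is
$X^{\wedge m}=(X_1\mid X_1-X_2,\ldots,X_1-X_m)$. We have
\begin{align}
  D(X_1\wedge X_2)&=D(X_1)+D(X_2)-D(X_1-X_2), \label{EqMeetD}\\
  J(Y,X_1\wedge X_2)&\le J(Y,X_1)+J(Y,X_2). \label{EqMeetJ}
\end{align}
The first formula is the chain rule. The second holds because its left side
equals $H(X_1+Y,X_2+Y)-H(X_1,X_2)$.

Irreducibility is used only in the next Lemma, whose proof is a standard
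extremal argument. We write $U_W$ for a uniform element of a subspace $W$.

\begin{lemma} \label{LemSub}
  If $N$ is an invariant source and $W$ a subspace of $V$, then
  $$
    D(U_W+N)\le D(U_W)D(N)/v.
  $$
\end{lemma}

\paragraph*{Proof.}
As $H(U_W+N)=\log|W|+H(N\bmod W)$, we must show that
$$
  \Phi(W)=H(N)-H(N\bmod W)-H(N)\log|W|/v
$$
is never positive. This function is $G$-invariant and satisfies
$\Phi(W_1+W_2)+\Phi(W_1\cap W_2)\ge\Phi(W_1)+\Phi(W_2)$. Hence the sum of all
subspaces maximising $\Phi$ also maximises $\Phi$. This sum is $G$-invariant,
so it is $0$ or $V$, and $\Phi(0)=\Phi(V)=0$.
\proofend

~

For random vectors $A$ and $B$, the \emph{Ruzsa distance} $d[A;B]$ is
$H(A'-B')-\frac12H(A)-\frac12H(B)$, where $A'$ and $B'$ are independent copies.
We quote the entropic polynomial Freiman--Ruzsa theorem
\cite[Theorem 1.3]{ggmt2} and the entropic Balog--Szemer\'edi--Gowers lemma
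\cite[Lemma A.2]{ggmt1}.

\begin{theorem} \label{ThmPFR}
  Let $A$ and $B$ be jointly distributed random vectors in $V$.

  {\rm(i)} There is a subspace $W$ with $d[A;U_W]\ll d[A;B]$.

  {\rm(ii)} The mean of $d[(A\mid A+B=z);(B\mid A+B=z)]$, with $z$ distributed
  as $A+B$, is at most $3I(A;B)+2H(A+B)-H(A)-H(B)$.
\end{theorem}

\begin{defi}
  A source $T$ is \emph{$\varepsilon$-linear} if, for all invariant sources $N$
  independent of $T$,
  $$
    D(T+N)\le D(T)D(N)/v+\varepsilon .
  $$
  Equivalently, $J(T,N)\ge H(T)D(N)/v-\varepsilon$.
\end{defi}

\begin{lemma} \label{LemLinear}
  {\rm(i)} Every source $T$ is $O(J(T,T'))$-linear.

  {\rm(ii)} Let $A$ and $B$ be jointly distributed with a common label, and
  suppose that $H(A)=H(B)=H(A+B)$. Then $A$ and $(A\mid A+B)$ are both
  $O(I(A;B))$-linear.
\end{lemma}

\paragraph*{Proof.}
First let $T$ have no label, let $W$ be any subspace, and put $d=d[T;U_W]$.
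Since $H(T+U_W)$ is at least $H(T)$ and at least $\log|W|$, we have
$|H(T)-\log|W||\le2d$ and $J(U_W,T)\le2d$. By \eqref{EqJ},
$$
  H(T+N)\ge H(T+N+U_W)-2d\ge H(N+U_W)-2d .
$$
So Lemma \ref{LemSub} shows that $T$ is $4d$-linear. The defining inequality
can be averaged over a label of $T$, with $W$ depending on the label.

Now (i) follows from Theorem \ref{ThmPFR}(i), because the mean of $d[T;-T']$
over both labels is $J(T,T')$. The assertion on $(A\mid A+B)$ follows from the
two parts of Theorem \ref{ThmPFR} together. Finally, we have
$D(A+N)\le D((A\mid A+B)+N)$ and $D(A\mid A+B)=D(A)+I(A;B)$, which gives the
assertion on $A$.
\proofend

~

This already settles Problem \ref{prob} when both $H(Y)$ and $D(X)$ are
comparable to $v$.

\begin{lemma} \label{LemMiddle}
  For every $\gamma>0$ there is $c=c(p,\gamma)>0$ with the following property.
  If $Y$ is an invariant source with $H(Y)\ge\gamma v$, and $X$ is a source
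  with $D(X)\ge\gamma v$, then $J(Y,X)\ge cv$.
\end{lemma}

\paragraph*{Proof.}
Suppose that $2^rJ(Y,X)\le\gamma v/2$ for some integer $r\ge1$. By
\eqref{EqJ}, for $1\le m\le2^r$ we have
$$
  \gamma v\le H(Y^{+m})\le H(X)+mJ(Y,X)\le(1-\gamma/2)v .
$$
By the pigeonhole principle, one of the sources $T=Y^{+2^i}$ with $0\le i<r$
has $J(T,T')\le v/r$. Lemma \ref{LemLinear}(i) with $N=T'$ then gives
$v/r\ge\gamma^2v/2-O(v/r)$. Hence $r\ll\gamma^{-2}$.
\proofend

\section{Upper bounds for the overlap} \label{SecUpper}

We show here that entropy is nearly additive for sums of invariant sources of
small entropy, and that deficiency is nearly additive for meets of invariant
sources of small deficiency. The two statements are dual, and we prove them
together.

Let $X$ be an invariant source, and let $\bX=(X_1,\ldots,X_m)$ consist of
independent copies of $X$. For a subspace $\cC$ of $\F_p^m$, let $h_X(\cC)$ be
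the joint entropy of the linear combinations $c\cdot\bX$ with $c\in\cC$, and
put
$$
  h^*_X(\cC)=v\dim\cC-mH(X)+h_X(\cC^\perp).
$$
Throughout this section, $f$ stands for either $h$ or $h^*$. In both cases
$f_X$ vanishes at $0$, is increasing and submodular, is invariant under
permutations of the coordinates, and is additive on subspaces with disjoint
supports. It follows that
$$
  f_X(\cB\mid\cC)=f_X(\cB+\cC)-f_X(\cC)
$$
decreases when $\cC$ is enlarged. Let $F_X(m)$ be the value of $f_X$ on the
line spanned by $(1,\ldots,1)\in\F_p^m$. Thus $F_X(m)=H(X^{+m})$ if $f=h$, and
$F_X(m)=D(X^{\wedge m})$ if $f=h^*$.

\begin{defi}
  The \emph{size} of $X$ is $\|X\|=F_X(1)$, and its \emph{overlap} is
  \begin{equation} \label{EqSigma}
    \sigma(X)=p\|X\|-F_X(p)=\sum_{i=1}^{p-1}\bigl(F_X(1)+F_X(i)-F_X(i+1)\bigr).
  \end{equation}
\end{defi}

All terms of this sum are nonnegative, and $\sigma(X)\le p\|X\|$.

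Let $\cC_0\subset\cC_1$ be subspaces of $\F_p^m$ whose dimensions differ by
one. We define an invariant source $X[\cC_1/\cC_0]$ as follows. For $f=h$, it
is $c\cdot\bX$ for some $c\in\cC_1\setminus\cC_0$, with all $c_0\cdot\bX$ for
$c_0\in\cC_0$ added to the label. For $f=h^*$, it is the source obtained in the
same way from the pair $\cC_1^\perp\subset\cC_0^\perp$. The choice of $c$ does
not affect sizes, overlaps or linearity. For every subspace $\cB$ of $\F_p^n$
we have
\begin{equation} \label{EqChild}
  f_{X[\cC_1/\cC_0]}(\cB)=f_X(\cB\otimes\cC_1\mid\F_p^n\otimes\cC_0).
\end{equation}
For $h$ this is the definition, applied to an $n\times m$ array of copies of
$X$. For $h^*$ it follows from the case of $h$ and the identity
$$
  (\cB\otimes\cC_1+\F_p^n\otimes\cC_0)^\perp
    =\cB^\perp\otimes\cC_0^\perp+\F_p^n\otimes\cC_1^\perp .
$$

Identify $\cE=\F_p^p$ with the space of functions on $\F_p$, and let $\cP_j$ be
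the subspace of polynomials of degree less than $j$. In analogy with channel
polarization \cite{ar}, we split $p$ copies of $X$ into the \emph{children}
$X_{(j)}=X[\cP_j/\cP_{j-1}]$, for $1\le j\le p$. By \eqref{EqChild},
\begin{equation} \label{EqSizes}
  \|X_{(1)}\|=F_X(p),\qquad \sum_{j=2}^p\|X_{(j)}\|=\sigma(X),\qquad
  \sum_{j=1}^p\|X_{(j)}\|=p\|X\|.
\end{equation}
We regard $\cE\otimes\cE$ as the space of functions of $(x,y)\in\F_p^2$, and
define the \emph{defect}
$$
  \Delta(X)=f_X(\cP_1\otimes\cE)+f_X(\cE\otimes\cP_1)-f_X(\cP_1\otimes\cP_1)
            -f_X(\cP_1\otimes\cE+\cE\otimes\cP_1)\ge0 .
$$
For $f=h$, the next two Lemmas are versions of the chain rule and of the
``endgame'' of \cite{ggmt2}.

\begin{lemma} \label{LemChain}
  We have $\sum_{j=1}^p\sigma(X_{(j)})\ge p\,\sigma(X)+\Delta(X)$.
\end{lemma}

\paragraph*{Proof.}
By \eqref{EqChild} we have $F_{X_{(1)}}(p)=f_X(\cP_1\otimes\cP_1)$, while for
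$j\ge2$
$$
  F_{X_{(j)}}(p)=f_X(\cP_1\otimes\cP_j\mid\cE\otimes\cP_{j-1})
  \le f_X(\cP_1\otimes\cP_j\mid\cP_1\otimes\cP_{j-1}+\cE\otimes\cP_1).
$$
The right sides telescope to $f_X(\cP_1\otimes\cE\mid\cE\otimes\cP_1)$. Hence
$$
  \sum_{j=1}^pF_{X_{(j)}}(p)\le f_X(\cP_1\otimes\cE)-\Delta(X)
     =pF_X(p)-\Delta(X),
$$
and the claim follows from \eqref{EqSizes}.
\proofend

\begin{lemma} \label{LemEnd}
  The source $T=X[\spn{1,x}/\spn1]$ is $O(\Delta(X))$-linear, and
  $$
    \sigma(X)/p\le\|T\|\le p^2\|X\|,\qquad
    \sigma(T)\ll\|T\|^2/v+\Delta(X).
  $$
  Moreover, $T$ has the same size and overlap as $(X_{(1)})_{(2)}$.
\end{lemma}

\paragraph*{Proof.}
The last assertion follows from \eqref{EqChild}, since
$\spn{1,x}=\cP_2\otimes\cP_1$. The upper bound on $\|T\|$ is trivial. For the
lower bound, let $1\le i<p$, and let $S\subseteq\F_p^2$ consist of one point
with $x=1$ and $i$ points with $x=0$. Let $\cC$ be spanned by $1$ and the
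functions vanishing on $S$. Then
$$
  \|T\|=f_X(\spn x\mid\spn1)\ge f_X(\spn x\mid\cC)=F_X(1)+F_X(i)-F_X(i+1),
$$
and we sum over $i$.

The spaces $\spn{1,x}$, $\spn{1,y}$ and $\spn{1,x+y}$ differ by permutations of
$\F_p^2$, so $f_X$ takes the same value on them. By submodularity,
$$
  \Delta_0=f_X(\spn{1,x})+f_X(\spn{1,y})-f_X(\spn1)-f_X(\spn{1,x,y})
  \le\Delta(X).
$$
If $f=h$, take $A=x\cdot\bX$ and $B=y\cdot\bX$, with $1\cdot\bX$ added to the
label; then $T=A$. If $f=h^*$, choose $a,b\in\spn1^\perp$ with
$$
  (a\cdot x,\,a\cdot y)=(1,0),\qquad (b\cdot x,\,b\cdot y)=(-1,1),
$$
and take $A=a\cdot\bX$ and $B=b\cdot\bX$, with all $c\cdot\bX$ for
$c\in\spn{1,x,y}^\perp$ added to the label. Modulo $\spn{1,x,y}^\perp$, the
vectors $a$, $b$ and $a+b$ span $\spn{1,y}^\perp$, $\spn{1,x+y}^\perp$ and
$\spn{1,x}^\perp$, respectively; so here $T=(A\mid A+B)$. In both cases
$H(A)=H(B)=H(A+B)$ and $I(A;B)=\Delta_0$. By Lemma \ref{LemLinear}(ii), $T$ is
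$O(\Delta(X))$-linear.

It remains to bound $\sigma(T)$. The $i$th term of \eqref{EqSigma} for $T$ is
$H(T)-J(T,N)$ with $N=T^{+i}$ if $f=h$, and it is $D(T+N)$ with
$N=-T^{\wedge i}$ if $f=h^*$. By linearity, this term is at most
$F_T(1)F_T(i)/v+O(\Delta(X))$ in either case, and $F_T(i)\le p\|T\|$.
\proofend

\begin{prop} \label{PropOverlap}
  For $f=h$ and for $f=h^*$, every invariant source $X$ of positive size
  satisfies
  $$
    \sigma(X)\ll\frac{\|X\|}{\log(2v/\|X\|)} .
  $$
\end{prop}

\paragraph*{Proof.}
Put $\rho=\sigma(X)/\|X\|\le p$; we may assume $\rho>0$. The $p^2$ sources
$(X_{(i)})_{(j)}$ have total size $p^2\|X\|$. By Lemma \ref{LemChain}, applied
twice, their total overlap is at least $p^2\sigma(X)+\Delta(X)$. Let $\rho_1$
be the largest ratio of overlap to size among those of positive size, and put
$\delta=(\rho_1-\rho)p^2\|X\|$. Then $\delta\ge\Delta(X)\ge0$. Treating
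$(X_{(1)})_{(2)}$ separately, we also get
$$
  p^2\sigma(X)\le\rho_1\bigl(p^2\|X\|-\|T\|\bigr)+\sigma(T),
$$
with $T$ as in Lemma \ref{LemEnd}. Therefore
$$
  \delta\ge\rho\|T\|-\sigma(T)\ge\rho\|T\|-O\bigl(\|T\|^2/v+\delta\bigr).
$$
If $\|X\|\le c_1\rho v$ for a small enough constant $c_1>0$, it follows that
$\delta\gg\rho\|T\|\gg\rho^2\|X\|$. In that case we have found an invariant
source of size at most $p^2\|X\|$ whose ratio $\rho_1$ satisfies
$\rho_1-\rho\gg\rho^2$, and hence $1/\rho-1/\rho_1\gg1$.

We repeat this step. The ratio increases, and after $j$ steps the size is at
most $p^{2j}\|X\|$. So we can continue as long as $p^{2j}\|X\|\le c_1\rho v$.
But only $O(1/\rho)$ steps are possible, since each of them lowers the
reciprocal of the ratio by a constant. Thus $\log(2v/\|X\|)\ll1/\rho$.
\proofend

\section{Growth} \label{SecGrowth}

\subsection{Small entropy}

Iterating Proposition \ref{PropOverlap} directly would lose a large power of
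$\log L$. To lose only the first power, we compare the overlap at every scale
with the final rate of growth. Here we take $f=h$.

\begin{prop} \label{PropLow}
  There is a constant $\gamma_0>0$, depending only on $p$, such that every
  invariant source $Y$ with $H(Y)=v/L>0$ satisfies $H(Y^{+m})\ge\gamma_0v$ for
  some $m\ll L\log2L$.
\end{prop}

\paragraph*{Proof.}
Let $\gamma_0\le1/(2p)$, and suppose that $m=p^r$ and
$H(Y^{+m})\le\gamma_0v$. Put $\kappa=H(Y^{+m})/m$. The increments
$J(Y,Y^{+i})$ decrease with $i$, so $J(Y,Y^{+m})\le\kappa$. Let
$$
  N=\sum_{\lambda\in\F_p^*}\lambda N_\lambda,
$$
where the $N_\lambda$ are independent copies of $Y^{+m}$. Then $N$ is invariant
and $D(N)\ge v/2$. By \eqref{EqJ}, we have $J(\lambda Y,N)\le\kappa$ for all
$\lambda\in\F_p$.

For $0\le j\le r$, let $\sigma_j$ and $\Delta_j$ be the overlap and the defect
of $Y^{+p^j}$, and let $T_j$ be the source attached to it by Lemma
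\ref{LemEnd}. As $T_j$ is a linear combination of $p^{j+2}$ independent copies
of $Y$ with an enlarged label, we have $J(T_j,N)\le p^{j+2}\kappa$. On the
other hand, linearity gives $J(T_j,N)\ge\sigma_j/(2p)-O(\Delta_j)$. So there is
a constant $K$, independent of $\gamma_0$, with
\begin{equation} \label{EqK}
  \sigma_j\le K(p^j\kappa+\Delta_j).
\end{equation}

The first child of $Y^{+p^j}$ is $Y^{+p^{j+1}}$. By \eqref{EqSizes}, the other
children have total size $\sigma_j\le p\gamma_0v$. If $\gamma_0$ is small
enough, Proposition \ref{PropOverlap} shows that their total overlap is at most
$\sigma_j/(2K)$. Lemma \ref{LemChain} and \eqref{EqK} now yield, for $j<r$,
$$
  \sigma_{j+1}\ge p\sigma_j+\Delta_j-\frac{\sigma_j}{2K}
              \ge p\sigma_j+\frac{\sigma_j}{2K}-p^j\kappa .
$$
Put $M=\max\{2K,p\}$. If we had $\sigma_j>Mp^j\kappa$ for some $j\le r$, this
inequality would persist up to $j=r$, although $\sigma_r\le p^{r+1}\kappa$.
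Hence $\sigma_j\le Mp^j\kappa$ for all $j\le r$, and telescoping gives
$$
  \frac vL=H(Y)=\kappa+\sum_{j=0}^{r-1}\frac{\sigma_j}{p^{j+1}}
     \le(1+rM)\kappa\le\frac{(1+rM)v}{p^r}.
$$
Thus $p^r\ll L\log2L$, and the first power of $p$ beyond this bound has the
required property.
\proofend

\subsection{Small deficiency}

The dual of the preceding argument would lose a second logarithm. We avoid this
by an inequality obtained with the copying device of Zhang and Yeung
\cite{zhye}.

Let $Z$ be uniform on $V$ and independent of all sources. A \emph{look of type}
$X$ is the sum of $Z$ and a fresh copy of $X$, with the label of that copy. If
$A$ and $B$ are looks of types $X_A$ and $X_B$, then
\begin{equation} \label{EqLook}
  I(A;B)=D(X_A-X_B).
\end{equation}
A group of $m$ looks of type $X$ amounts to one look of type $X^{\wedge m}$,
because the differences between these looks are independent of $Z$ and of all
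other looks.

\begin{lemma} \label{LemCopy}
  For looks $A$, $B$, $C$ of types $X_A$, $X_B$, $X_C$ we have
  $$
    I(A;B)\le2I(A;B\mid C)+D\bigl(X_C-X_C'-(X_A\wedge X_B)\bigr).
  $$
\end{lemma}

\paragraph*{Proof.}
Draw $\tilde X_A$, with fresh randomness, from the conditional law of $X_A$
given $X_A-X_B$ and the labels. Put $\tilde Z=Z+X_A-\tilde X_A$ and
$\tilde C=\tilde Z+X_C'$. The look $A$ is uniform and independent of
$(X_A,X_B,\tilde X_A)$. Hence, given $(A,B)$ and the labels, $Z=A-X_A$ and
$\tilde Z=A-\tilde X_A$ are independent and identically distributed. It follows
that $I(C;\tilde C\mid A,B)=0$ and $I(A;B\mid\tilde C)=I(A;B\mid C)$.

Put $\Theta(C)=I(A;B)-I(A;B\mid C)=I(C;A)+I(C;B)-I(C;A,B)$. We apply the
identity
$$
  I(C,\tilde C;U)=I(C;U)+I(\tilde C;U)-I(C;\tilde C)+I(C;\tilde C\mid U)
$$
with $U=A$, $U=B$ and $U=(A,B)$, and obtain
$$
  I(A;B)\ge\Theta(C,\tilde C)\ge2\Theta(C)-I(C;\tilde C).
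$$
This says that $I(A;B)\le2I(A;B\mid C)+I(C;\tilde C)$. Finally, $I(C;\tilde C)$
is the deficiency of $X_C-X_C'-X_A+\tilde X_A$, which can only increase when we
condition on $X_A-X_B$ and $\tilde X_A$.
\proofend

\begin{prop} \label{PropPower}
  Every invariant source $X$ satisfies $D(X-X')\ll D(X)^{3/2}v^{-1/2}$.
\end{prop}

\paragraph*{Proof.}
Let $s(m)$ be the mutual information between two disjoint groups of $m$ looks
of type $X$. This function is increasing, $s(1)=D(X-X')$, and
$s(m)\le\min\{v,mD(X)\}$ by \eqref{EqMeetD} and \eqref{EqLook}. We may assume
$s(1)>0$. Among the powers of $2$, let $m_0$ maximise $s(m)/m^{3/2}$. It
suffices to prove that $s(m_0)\gg v$, for then $m_0\gg v/D(X)$, and
$s(1)\le vm_0^{-3/2}$ gives the result.

After replacing $X$ by $X^{\wedge m_0}$, we may thus assume that
$s(m)\le m^{3/2}a$ for all powers $m$ of $2$, where $a=s(1)>0$. We must show
that $a\gg v$.

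Let $a_i$ be the mutual information of two looks of type $X$, conditioned on
$i$ further such looks. By the chain rule, $s(m)=\sum_{0\le i,j<m}a_{i+j}$. So
for every power $m\ge2$ of $2$ we have
$\sum_{m/2\le i<m}a_i\le2s(m)/m\le2\sqrt m\,a$. Summing over dyadic ranges, we
find for all $m\ge1$ that
\begin{equation} \label{EqRoot}
  I(\text{one look}\,;\,m\text{ other looks})=a_0+\ldots+a_{m-1}
  \le12\sqrt m\,a .
\end{equation}
Put $m_1=2^{12}$. By \eqref{EqRoot}, there is $i<m_1$ with $a_i\le a/4$, and
clearly $i\ge1$. Let $P=X^{\wedge2}$, and let $R$ be the difference of two
independent copies of $X^{\wedge i}$. Lemma \ref{LemCopy}, with $C$ of type
$X^{\wedge i}$, gives
$$
  D(R-P)\ge a/2,\qquad\text{while}\quad D(R)=s(i)\le m_1^{3/2}a .
$$

We apply the Lemma a second time, to looks $A$ and $B$ of types $P$ and $R$; so
$I(A;B)\ge a/2$. A look of type $R$ arises from a look of type $X^{\wedge i}$
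by adding independent noise. Hence the mutual information between $A$ and $m$
looks of type $R$ is at most that between $2$ and $mi$ looks of type $X$. By
the chain rule and \eqref{EqRoot}, this is at most
$24\sqrt{mi+1}\,a\le24\sqrt{mm_1}\,a$. Taking for $m$ a large absolute constant
$m_2$, and using the chain rule again, we find $j$ with $1\le j<m_2$ such that
$I(A;B\mid C)\le a/8$ for a look $C$ of type $Q=R^{\wedge j}$. Adding an
independent source does not increase the deficiency, so Lemma \ref{LemCopy}
yields
$$
  D(Q-Q')\ge a/4,\qquad\text{while}\quad D(Q)\le m_2m_1^{3/2}a .
$$
The source $Q$ is invariant, and for $f=h^*$ the first term of \eqref{EqSigma}
shows that $\sigma(Q)\ge D(Q-Q')\gg D(Q)$. By Proposition \ref{PropOverlap}
this forces $D(Q)\gg v$, and so $a\gg v$.
\proofend

\begin{cor} \label{CorHigh}
  If $X$ and $Y$ are invariant sources and $H(Y)\ge\gamma_0v$, then
  $J(Y,X)\gg D(X)$.
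\end{cor}

\paragraph*{Proof.}
Put $d_j=D(X^{\wedge2^j})$; we may assume $d_0>0$. By \eqref{EqMeetD} and
Proposition \ref{PropPower}, there is a constant $K\ge1$ with
$$
  d_{j+1}\ge2d_j\bigl(1-K\sqrt{d_j/v}\bigr).
$$
Let $\gamma_1=(20K)^{-2}$. As long as $d_j\le\gamma_1v$, we have
$d_{j+1}\ge\frac32d_j$. So there is a least $r\ge0$ with $d_r>\gamma_1v$, and
summing a geometric series gives $\sum_{j<r}K\sqrt{d_j/v}\le\frac12$. Hence
$v\ge d_r\ge2^{r-1}d_0$. By \eqref{EqMeetJ} and Lemma \ref{LemMiddle},
$$
  2^rJ(Y,X)\ge J(Y,X^{\wedge2^r})\gg v\ge2^{r-1}D(X),
$$
as required.
\proofend

\section{Constructions} \label{SecCon}

We now show that our bounds are attained, up to constants, by pairs $(k,q)$
similar to those of \cite{wiwo} and \cite{ko}. The following family exists in
every characteristic.

Let $\ell=3$ if $p\ne3$, and $\ell=5$ if $p=3$. Let $\F_{q_0}$ be the field
generated over $\F_p$ by the $\ell$th roots of unity, and let $\ell^a$ be the
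exact power of $\ell$ dividing $q_0-1$. For a large power $r$ of $\ell$, put
$$
  q=q_0^r,\qquad t=\ell^ar,\qquad k=(q-1)/t .
$$
As $\ell$ is odd, $q_0$ has order $r$ modulo $t$. So a generator $\zeta$ of
$\Gamma$ generates $\F_q$ over $\F_p$, and $L\asymp r/\log r$.

\begin{prop} \label{PropCon}
  For these pairs, $g(k,q)\ge r$ and $\tau(k,q)\ge\frac15r\log r$.
\end{prop}

\paragraph*{Proof.}
We use coordinates with respect to the basis $1,\zeta,\ldots,\zeta^{r-1}$ of
$\F_q$ over $\F_{q_0}$. Since $\zeta^r\in\F_{q_0}$, a uniform element $Y$ of
$\Gamma$ has a single nonzero coordinate, whose position is uniform and whose
value is a uniform $\ell^a$th root of unity. In particular, $g(k,q)\ge r$.

For the second bound we use the standard second moment method. Let $\psi$ be a
nontrivial additive character of $\F_{q_0}$, let $\beta$ be its mean over the
$\ell^a$th roots of unity, and put $\phi(x)=\sum_i\psi(x_i)$. With
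$\lambda_1=1-(1-\beta)/r$ and $\lambda_2=1-2\,{\rm Re}(1-\beta)/r$, we have
$$
  \E\,\phi(Y^{+m})=r\lambda_1^m,\qquad
  \E\,|\phi(Y^{+m})|^2=r+r(r-1)\lambda_2^m .
$$
As $0\le\lambda_2\le|\lambda_1|^2$, the variance of $\phi(Y^{+m})$ is at most
$r$. If $m\le\frac15r\log r$, its mean has absolute value at least
$r(1-2/r)^m\ge r^{0.55}$. Under the uniform distribution, $\phi$ has mean $0$
and variance $r$. By Chebyshev's inequality, the total variation distance
between the two distributions tends to $1$ as $r\to\infty$.
\proofend

~

The same family shows that Theorem \ref{ThmMain} is sharp. Indeed, suppose that
its conclusion holds for this $Y$ with some $\theta$. Then
$D(Y^{+m})\le e^{-\theta m}r\log q_0$, and Pinsker's inequality gives
$\tau(k,q)\ll\theta^{-1}\log r$. Hence $\theta\ll1/r\asymp1/(L\log L)$.

\section{Proof of Theorems \ref{ThmMain}, \ref{Thm2}, and \ref{Thm1}}
\label{SecProof}

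\paragraph*{Proof of Theorem \ref{ThmMain}.}
Replace $X$ by $\alpha X$, where $\alpha$ is an independent uniform element of
$G$ that serves as the label. This makes $X$ an invariant source. It changes
neither $H(X)$ nor $H(X+Y)$, because $Y$ has $G$-invariant distribution. By
Proposition \ref{PropLow}, there is $m\ll L\log2L$ with
$H(Y^{+m})\ge\gamma_0v$. Now \eqref{EqJ} and Corollary \ref{CorHigh} give
$$
  m\bigl(D(X)-D(X+Y)\bigr)=mJ(Y,X)\ge J(Y^{+m},X)\gg D(X),
$$
which is the assertion.
\proofend

\paragraph*{Proof of Corollary \ref{CorOrbit}.}
For the first claim, take $X$ uniform on $A$ and $Y$ uniform on $\Omega$. For
the second, put $n=\dim V$ and $m=\lceil2\theta^{-1}\log(2+\theta n)\rceil$,
and let $A$ be the set of sums of $m$ elements of $\Omega$. By the first claim,
$A$ has density at least $e^{-\delta}$, where
$\delta=ve^{-\theta m}\ll1/(\theta^2n)$. Choose a basis of $V$ inside $\Omega$.
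By the bounded differences inequality \cite{mc}, two sets of density at least
$e^{-\delta}$ are within Hamming distance $\sqrt{2n\delta}\ll1/\theta$ of each
other in this basis. Applying this to $A$ and $x-A$, we write any $x\in V$ as a
sum of $2m+O(1/\theta)$ elements of $\Omega$.
\proofend

\paragraph*{Proof of Theorem \ref{Thm2}.}
The lower bounds are given by Proposition \ref{PropCon}. For the upper bound,
let $Y$ be uniform on $\Gamma$. Theorem \ref{ThmMain} gives
$D(Y^{+m})\le e^{-\theta m}L\log t$, so there is $m\ll L(\log2L)^2$ with
$$
  D(Y^{+m})\le\tfrac1{640}\log t .
$$
If $\log t\le80$, Pinsker's inequality shows that $\tau(k,q)\le m$.

Suppose that $\log t>80$. Let $\mu$ be the law of $Y^{+m}$, and let $B$ be the
set of $x$ with $q\mu(x)>\sqrt t$. Since
$$
  D(Y^{+m})=\sum_x\mu(x)\log(q\mu(x))\ge\tfrac12\mu(B)\log t-1,
$$
we have $\mu(B)\le1/20$. Let $\nu$ be the restriction of $\mu$ to the
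complement of $B$, and let $\hat\nu(\xi)=\sum_x\nu(x)\chi(\xi x)$, where $\chi$
is a nontrivial additive character of $\F_q$. By Parseval's identity,
$\sum_\xi|\hat\nu(\xi)|^2\le\sqrt t$. As $\nu$ is $\Gamma$-invariant, $\hat\nu$
is constant on the cosets of $\Gamma$. Hence $|\hat\nu(\xi)|^2\le t^{-1/2}$ for
$\xi\ne0$, and
$$
  \sum_{\xi\ne0}|\hat\nu(\xi)|^6\le t^{-1/2}.
$$
So $\nu*\nu*\nu$ is within $\ell^1$-distance $t^{-1/4}$ of the constant
function of the same total mass. It follows that $\mu*\mu*\mu$ is within
$\ell^1$-distance $6\mu(B)+t^{-1/4}\le1/2$ of the uniform distribution. Thus
$\tau(k,q)\le3m$.
\proofend

\paragraph*{Proof of Theorem \ref{Thm1}.}
The set $A$ of sums of $\tau(k,q)$ nonzero $k$th powers has at least $3q/4$
elements. So $A$ meets $a-A$ for every $a\in\F_q$, and
$g(k,q)\le2\tau(k,q)$. The upper bound now follows from Theorem \ref{Thm2},
and the lower bound was noted in the introduction.
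\proofend

\begin{thebibliography}{00}

\bibitem{assv} E. Abbe, C. Sandon, V. Shashkov, and M. Viazovska, Polynomial
        Freiman--Ruzsa, Reed--Muller codes and Shannon capacity,
        arXiv:2411.13493.

\bibitem{ar} E. Ar{\i}kan, Channel polarization: a method for constructing
        capacity-achieving codes for symmetric binary-input memoryless
        channels, IEEE Trans. Inform. Theory 55 (2009), 3051--3073.

\bibitem{cocosp} A. Cochrane, T. Cochrane, and C. Spencer, Stepanov's method
        and uniform sumset estimates in arbitrary finite fields,
        arXiv:2611.28533.

\bibitem{coci} T. Cochrane and J. Cipra, Sum-product estimates applied to
        Waring's problem over finite fields, Integers 12 (2012), 385--403.

\bibitem{coza} A. Cohen and D. Zakharov, Moderate-doubling sets in $\F_2^n$
        intersect subspaces, arXiv:2512.19884.

\bibitem{gaso} C. Garcia and P. Sol\'e, Diameter lower bounds for Waring graphs
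        and multiloop networks, Discrete Math. 111 (1993), 257--261.

\bibitem{gl} A.\,A. Glibichuk, Sums of powers of subsets of an arbitrary finite
        field, Izv. Math. 75 (2011), 253--285.

\bibitem{glko} A.\,A. Glibichuk and S.\,V. Konyagin, Additive properties of
        product sets in fields of prime order, in: Additive combinatorics, CRM
        Proc. Lecture Notes 43, 279--286, Amer. Math. Soc., Providence, 2007.

\bibitem{ggmt1} W.\,T. Gowers, B. Green, F. Manners, and T. Tao, On a
        conjecture of Marton, Ann. of Math. (2) 201 (2025), 515--549.

\bibitem{ggmt2} W.\,T. Gowers, B. Green, F. Manners, and T. Tao, Marton's
        conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

\bibitem{he} T. Helleseth, On the covering radius of cyclic linear codes and
        arithmetic codes, Discrete Appl. Math. 11 (1985), 157--173.

\bibitem{ko} K. Kononen, More exact solutions to Waring's problem for finite
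        fields, Acta Arith. 145 (2010), 209--212.

\bibitem{masc} A. Mar\'oti and S.\,V. Skresanov, Bounds for the diameters of
        orbital graphs of affine groups, arXiv:2205.03593.

\bibitem{mc} C. McDiarmid, On the method of bounded differences, in: Surveys in
        combinatorics 1989, 148--188, Cambridge Univ. Press, Cambridge, 1989.

\bibitem{wi} A. Winterhof, On Waring's problem in finite fields, Acta Arith. 87
        (1998), 171--177.

\bibitem{wiwo} A. Winterhof and C. van de Woestijne, Exact solutions to
        Waring's problem for finite fields, Acta Arith. 141 (2010), 171--190.

\bibitem{wyzi} A.\,D. Wyner and J. Ziv, A theorem on the entropy of certain
        binary sequences and applications I, IEEE Trans. Inform. Theory 19
        (1973), 769--772.

\bibitem{zhye} Z. Zhang and R.\,W. Yeung, On characterization of entropy
        function via information inequalities, IEEE Trans. Inform. Theory 44
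        (1998), 1440--1452.

\end{thebibliography}

\end{document}
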